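\documentclass[english,12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cH{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\abs}[1]{{\lvert#1\rvert}}
\newcommand{\ceil}[1]{\lceil#1\rceil}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{setting}[subsubsection]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title[Lattice points on analytic convex surfaces]{Lattice points on analytic convex surfaces and points of given denominator on cubic surfaces}
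\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dilate by $R$ of a closed real-analytic convex surface around the origin of $\RR^3$ contains $O(R^{1+\eps})$ lattice points. This proves Schmidt's conjecture in dimension three for analytic bodies, and the exponent is optimal. The same bound holds for smooth strictly convex surfaces having no contact of infinite order with a cubic. The main step is the bound $O(q^{1+\eps})$ for the number of rational points with denominator $q$ in a bounded part of a cubic surface, valid for every $q$.
\end{abstract}

\maketitle

\section{Introduction}

Andrews \cite{An} proved that the boundary of the dilate $R\Omega$ of a strictly convex body $\Omega\subset\RR^n$ contains $O(R^{n-2+2/(n+1)})$ lattice points. When $n\geq 3$ and the boundary is smooth with non-vanishing Gaussian curvature, the true bound is expected to be $O(R^{n-2+\eps})$, as it is for spheres. This is known as Schmidt's conjecture. It originates in \cite{Sc85,Sc86}, and is stated in this form by Iosevich and Taylor \cite[(1.3)]{IT}. Here we prove it for $n=3$ and analytic boundaries. We first state the results on convex surfaces, and then the theorem on cubic surfaces on which they depend.

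\subsection{Lattice points on convex surfaces}

By a convex body we mean a compact convex subset of $\RR^3$ with the origin in its interior. For such a body, with boundary $S$, and for a real number $R\geq1$, put
\[
Z_S(R)=\#\,(RS\cap\ZZ^3).
\]

\begin{introthm}\label{thmA}
Let $\Omega\subset\RR^3$ be a convex body whose boundary $S$ is a real-analytic surface. For every $\eps>0$ there is a constant $c=c(S,\eps)$ such that, for all real $R\geq1$,
\[
Z_S(R)\leq cR^{1+\eps}.
\]
\end{introthm}

No assumption is made on the curvature. The exponent cannot be lowered, since for the unit sphere the pigeonhole principle gives arbitrarily large $R$ with $Z_S(R)\gg R$. In this dimension Andrews' exponent is $3/2$. For smooth surfaces of positive curvature, Guo's estimate for the lattice point discrepancy \cite{Guo} gives $231/158+\eps$, and a theorem of Huang \cite{Hu} gives the conjectured bound on average over integers $R$. Pila \cite{Pi04} obtained $O(R^\eps)$ for the transcendental part of a compact subanalytic surface, which gives no information when $S$ is algebraic.

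Analyticity enters only through strict convexity and the following property of a $C^\infty$ surface $S$.
\begin{itemize}
\item[$(*)$] If the restriction to $S$ of a real polynomial of degree at most $3$ vanishes to infinite order at one point, then it vanishes on all of $S$.
\end{itemize}

\begin{introthm}\label{thmB}
The conclusion of Theorem \ref{thmA} holds for every strictly convex body whose boundary is $C^\infty$ and satisfies $(*)$.
\end{introthm}

This includes quasi-analytic boundaries, as well as smooth boundaries having only contact of finite order with cubic surfaces. For smooth bodies that fail $(*)$ we do not prove the conjecture; see Remark \ref{rem:smooth}.

\subsection{Points of given denominator on cubic surfaces}

The determinant method of Bombieri and Pila \cite{BP} places the lattice points of $RS$ on $O(R^\eps)$ algebraic surfaces. Those of degree at least $4$ are handled by the work of Salberger \cite{Sa23}, and planes and quadrics cause no trouble. This part of the argument is a short combination of known results. The difficulty is that $S$ may be the oval of a cubic surface, such as the bounded component of
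\[
100(x^2+y^2+z^2)+x^3+2y^3+4z^3=100 .
\]
For affine cubic surfaces the determinant method stops at an exponent larger than $1$. The bound of \cite{Sa23} and \cite[Theorem 1.5]{CDHNV} for the integral points of size at most $B$ is $O(B^{2/\sqrt3+\eps})$; see \cite{Liu} for a recent discussion. We reach the exponent $1$ for the dilates of a fixed surface.

\begin{introthm}\label{thmC}
Let $F\in\ZZ[x_0,x_1,x_2,x_3]$ be an absolutely irreducible cubic form. Assume that the surface $F=0$ in $\PP^3$ is not a cone and has no real singular point with $x_0=0$. Then for all $C\geq1$, all $\eps>0$ and all integers $q\geq1$,
\[
\#\{x\in\ZZ^3 : \abs{x}\leq Cq,\ F(q,x)=0\}\ll_{F,C,\eps}q^{1+\eps}.
\]
\end{introthm}

Every smooth cubic surface over $\QQ$ satisfies the hypotheses. The exponent is optimal, for $C$ large, when the surface contains a rational line outside the plane $x_0=0$. The dimension growth bound for projective surfaces \cite{HB} gives this estimate on average over $q$, whereas Theorem \ref{thmC} holds for each $q$.

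\subsection{Cells and plane sections}

The proof of Theorem \ref{thmC} uses the denominator itself as a modulus. Modulo $q$, the point $(q:x)$ lies on the curve at infinity. It therefore belongs to one of about $q$ residue classes, where an unrelated modulus of the same size would give about $q^2$. By Taylor's formula, the determinant of four points in one class is divisible by $q^4$, which is also a bound for its size. So a class either contains a bounded number of points or is contained in a plane.

For the planar classes we use a version of Heath-Brown's $p$-adic determinant method \cite{HB} that takes the height of the plane into account. A class can contain many points only when its plane has small height and is tangent to the surface modulo a large divisor of $q$. Such planes lie on a curve modulo this divisor, and there are just few enough of them. When $q$ is not square-free, the singular points of the curve at infinity and the ramification of the Gauss map affect all these estimates. They are controlled by a decomposition into cells that is uniform in the prime, Proposition \ref{prop:cells}.

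Several ingredients come from earlier work. Lattices attached to tangent spaces occur in work of Elkies \cite{El} and Heath-Brown \cite{HB}. The gain from the height is of the kind found by Ellenberg and Venkatesh \cite{EV} and Walsh \cite{Wa}, and studied for curves in varying planes by Liu \cite{Liu}. Determinants at points with singular reduction were estimated by Salberger \cite{Sa07}. Browning and Verzobio \cite{BV} use a congruence condition to strengthen the determinant method on affine surfaces, in a different way.

Section \ref{sec:tools} collects the results that we quote. The cells are constructed in Section \ref{sec:cells}, and plane sections are studied in Section \ref{sec:planes}. Theorem \ref{thmC} is proved in Section \ref{sec:cubic}, and Theorems \ref{thmA} and \ref{thmB} in Section \ref{sec:convex}.

\section{Counting lemmas}\label{sec:tools}

We write $\abs{\cdot}$ for the maximum norm. For a prime $p$, the order $\ord=\ord_p$ of a vector or of a polynomial is the least valuation of its entries or coefficients. The number $\eps>0$ is arbitrarily small and may change from line to line.

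\subsection{Integral points}

We often use the \emph{trivial bound}: over any field, an affine algebraic set of dimension at most $m$, defined by equations of bounded degree, has $O(T^m)$ points in a product of sets of cardinality at most $T$.

\begin{thm}\label{thm:known}
The following bounds hold for $B,B_1,B_2\geq2$, with constants depending only on $\delta$ and $\eps$.
\begin{enumerate}
\item \textup{(\cite{BP}, \cite{Pi95})} A geometrically integral curve of degree $\delta$ in $\AA^2$ or $\AA^3$ has $O(B^{1/\delta+\eps})$ integral points with $\abs x\leq B$.
\item \textup{(\cite[Theorem 15]{HB}, see also \cite{BH})} Let $g\in\ZZ[y_1,y_2]$ be absolutely irreducible of degree $\delta$, and let $T$ be the maximum of $B_1^{m_1}B_2^{m_2}$ over the monomials $y_1^{m_1}y_2^{m_2}$ of $g$. The number of integral zeros of $g$ with $\abs{y_1}\leq B_1$ and $\abs{y_2}\leq B_2$ is
\[
O\bigl((B_1B_2)^\eps\exp(\log B_1\log B_2/\log T)\bigr).
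\]
\item \textup{(\cite[Theorem 7.2]{Sa23})} On a geometrically integral surface of degree $\delta$ in $\AA^3_\QQ$, all but $O(B^{2/\sqrt\delta+\eps})$ of the non-singular integral points with $\abs x\leq B$ lie on $O(B^{1/\sqrt\delta+\eps})$ geometrically integral curves of degree $O(1)$.
\end{enumerate}
\end{thm}

The next lemma is well known; compare \cite[Lemma 13]{BHS}.

\begin{lem}\label{lem:conic}
An ellipse or a hyperbola in $\RR^3$ contains $O_\eps(B^\eps)$ integral points with $\abs x\leq B$.
\end{lem}

\begin{proof}
Project the plane of the conic isomorphically onto a coordinate plane. If there are at least five points, the image has an equation with integer coefficients of size $B^{O(1)}$. Completing squares turns it into $U^2-dV^2=m$, with $dm\neq0$ and all quantities integers of size $B^{O(1)}$. The divisor bound in $\QQ(\sqrt d)$ leaves $O(B^\eps)$ solutions.
\end{proof}

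Recall also that a lattice of rank $n\leq3$ has a \emph{reduced basis} $b_1,\dots,b_n$. This means that $\abs{b_1}\leq\dots\leq\abs{b_n}$, that $\prod\abs{b_l}$ is comparable to the covolume, and that the coordinates of a vector $x=\sum y_lb_l$ satisfy $\abs{y_l}\ll\abs x/\abs{b_l}$.

\subsection{Congruences}

\begin{lem}\label{lem:cong}
In the following statements, the constants do not depend on the prime $p$ or on the exponent $m$.
\begin{enumerate}
\item If fixed integer polynomials have no common complex zero, and have a common zero modulo $p^m$, then $p^m$ divides a fixed positive integer.
\item If fixed integer polynomials define a finite reduced scheme over $\QQ$, then they have $O(1)$ common zeros modulo $p^m$.
\item Let $\Psi:\ZZ_p^n\to\ZZ_p^n$ be given by polynomials of degree at most $\delta$. The set of points at which $\Psi$ takes a given value modulo $p^m$, and its Jacobian determinant has order $s$, has measure at most $\delta^np^{s-nm}$.
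\item \textup{(\cite{Oe})} If $W\subset\AA^n_\QQ$ is a fixed algebraic set of dimension at most $d$, then $W(\QQ_p)\cap\ZZ_p^n$ meets $O(p^{dm})$ residue classes modulo $p^m$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the Nullstellensatz. In (2), the ideal contains a polynomial without multiple roots in each variable separately, and such a polynomial has $O(1)$ roots modulo $p^m$ by Hensel's lemma. Part (3) follows from the change of variables formula, since a fibre of $\Psi$ has at most $\delta^n$ non-degenerate points. Part (4) is Oesterl\'e's theorem, in which the constant is bounded by the degree of $W$.
\end{proof}

\section{Cells near the plane at infinity}\label{sec:cells}

\subsection{The decomposition}

\begin{setting}\label{setting}
Let $F\in\ZZ[x_0,\dots,x_3]$ be an absolutely irreducible cubic form, defining a surface $X\subset\PP^3$. Let $H$ be the plane $x_0=0$, put $f=F(0,x_1,x_2,x_3)$, and let $D\subset H$ be the curve $f=0$. In this section we assume that $f$ is irreducible over $\QQ$, that $X$ is smooth at every point of $D$, and that one of the following holds:
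\begin{itemize}
\item the singular points of $D$, if any, are ordinary nodes;
\item $f=c(x_1^2x_3-x_2^3)$ for some integer $c$.
\end{itemize}
We fix a sufficiently divisible positive integer $\nu$, depending only on $F$, and put $e=e_p=\ord_p\nu$. Implied constants depend on $F$ and $\eps$ but not on $p$. In particular $p^e=O(1)$.
\end{setting}

\begin{notation}\label{not}
For $k>e$, let $\cP_k$ be the set of primitive $P=(x_0,\dots,x_3)$ in $\ZZ_p^4$ with $F(P)=0$ and $\ord x_0=k$. As $X$ is smooth along $D$, Lemma \ref{lem:cong}(1) gives
\begin{equation}\label{eq:grad}
\ord\nabla F(P)\leq e\qquad(P\in\cP_k).
\end{equation}
A \emph{plane} is a primitive vector $a\in\ZZ_p^4$, and $a^\perp\subset\ZZ_p^4$ is its orthogonal. The inequality $\ord(a\wedge\nabla F(P))\geq i$ means that $\nabla F(P)$ is a multiple of $a$ modulo $p^i$. If $P\in a^\perp$ is a primitive zero of $F$, complete it to a basis $P,Y_1,Y_2$ of $a^\perp$ and write
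\begin{equation}\label{eq:h}
F(P+uY_1+vY_2)=h_1+h_2+h_3,
\end{equation}
with $h_l$ homogeneous of degree $l$ in $u,v$. Then $\ord h_1=\ord(a\wedge\nabla F(P))$. We put $\beta(a,P)=\min(\ord h_1,\ord h_2)$, which does not depend on the basis.
\end{notation}

\begin{prop}\label{prop:cells}
Let $k>e$. The set $\cP_k$ can be partitioned into $O(k)$ \emph{families}, and each family into \emph{cells}, so that for each family there are integers $0\leq s\leq j\leq k$ with the following properties.
\begin{enumerate}
\item[(a)] The family has $O(kp^{j-s})$ cells.
\item[(b)] Any two points of a cell are proportional modulo $p^j$, and any four satisfy
\[
\ord\det(P_1,P_2,P_3,P_4)\geq4j+\tfrac{11}6(k-j)-e.
\]
\item[(c)] For each plane $a$ and each $0\leq i\leq j$, there are $O(p^{s+2(k-i)})$ cells in the family containing a point $P$ with $\ord(a\wedge\nabla F(P))\geq i$.
\item[(d)] If $P$ is in the family and $P\in a^\perp$, then $\min(j,\beta(a,P))\leq s+e$.
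\end{enumerate}
\end{prop}

Here $s$ measures the proximity to a ramification point of the Gauss map, and $j$ differs from $k$ only near a cusp. Property (b) comes from the following lemma.

\begin{lem}\label{lem:four}
Let $F'$ be a form over $\ZZ_p$, and let $P_1,\dots,P_4\in\ZZ_p^4$ be primitive zeros of $F'$ that are proportional modulo $p^j$. Then
\[
\ord\det(P_1,\dots,P_4)\geq4j-\ord\nabla F'(P_1).
\]
\end{lem}

\begin{proof}
After scaling by units, $P_l=P_1+p^jY_l$ for $l=2,3,4$. Taylor's formula gives $\nabla F'(P_1)\cdot Y_l\equiv0\bmod p^j$, and Euler's identity gives $\nabla F'(P_1)\cdot P_1=0$. By Cramer's rule, $\det(P_1,Y_2,Y_3,Y_4)\,\nabla F'(P_1)\equiv0\bmod p^j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cells}]
All the statements are invariant under scaling the points by units.

\medskip\noindent\emph{Points away from a cusp.}
Consider the points at which $x_l$ is a unit, where $l\in\{1,2,3\}$ is such that $D$ has at most nodes in the chart $x_l\neq0$. A point lying in several such charts is assigned to the first one. To fix the notation take $l=3$, and write $P=(x_0,u,v,1)$. Put
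\[
g(u,v)=f(u,v,1),\qquad N(u,v)=\nabla F(0,u,v,1),\qquad
M=\begin{pmatrix}N&N_u&N_v\\0&g_u&g_v\end{pmatrix},
\]
so that $M$ is a $5\times3$ matrix. We have $g(u,v)\equiv0$ and $\nabla F(P)\equiv N(u,v)$ modulo $p^k$. Let $s$ be the minimum of $k$ and of the orders of the $3\times3$ minors of $M(u,v)$. A family is obtained by fixing $s$, and a cell by fixing $(u,v)$ modulo $p^k$. We set $j=k$. Then (b) follows from Lemma \ref{lem:four} and \eqref{eq:grad}.

Let $Z\subset\AA^2_\QQ$ be the scheme defined by $g$ and the minors. We claim that $Z$ is finite, reduced and disjoint from the singular points of $D$. At a node, $N=(\lambda,0,0,0)$ with $\lambda\neq0$. The minor formed by the first three rows is $\lambda(g_{uu}g_{vv}-g_{uv}^2)$, which is not zero. At a smooth point of $D$ with local parameter $t$, column operations show that the minors generate the same ideal in the local ring of $D$ as the entries of $N\wedge dN/dt$. So it suffices to show that this vector vanishes to order at most one. If $D$ is geometrically integral, this already holds for $\nabla f\wedge d(\nabla f)/dt$, since a tangent line meets $D$ with multiplicity at most $3$. Otherwise $D$ consists of three conjugate lines. On each of them $\nabla F$ is given by quadratic forms without common zero, and these define a non-constant map with ramification indices at most $2$. The claim follows.

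We prove (a) by estimating the measure of the set of $(u,v)\in\ZZ_p^2$ with $g\equiv0\bmod p^k$ and with the given value of $s$. The number of cells is at most $p^{2k}$ times this measure. Put $m=\ord(g_u,g_v)$.

Suppose that $s>e$. By the claim and Lemma \ref{lem:cong}(1),(2), we have $m\leq e$, and $(u,v)$ lies in $O(1)$ classes modulo $p^s$. Apply Lemma \ref{lem:cong}(3) to $g$ as a function of a variable for which the derivative has order $m$, and integrate over the other variable. This gives measure $O(p^{-s-k})$.

Suppose that $s\leq e$. The scheme $g=g_u=g_v=0$ is finite and reduced, because the singular points are nodes. For each $m<k/2$, the point $(u,v)$ thus lies in $O(1)$ classes modulo $p^m$, and the same argument gives measure $O(p^{-m}p^{m-k})$. The points with $m\geq k/2$ lie in $O(1)$ classes modulo $p^{\ceil{k/2}}$. The total measure is $O(kp^{-k})$. This proves (a).

Property (c) follows from (a) if $s=k$, and it is trivial if $i\leq e$. Assume that $s<k$ and $i>e$. Let $(u,v)$ belong to the residue class of one of the cells to be counted. By \eqref{eq:grad}, there are $m\leq e$ and a class of units $\lambda$ modulo $p^i$ such that
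\[
(\lambda N(u,v),\,g(u,v))\equiv(p^ma,\,0)\bmod p^i.
\]
The Jacobian matrix of the left side with respect to $(\lambda,u,v)$ has the same maximal minors as $M$, up to units. So three of the five components have a Jacobian determinant of order $s$. By Lemma \ref{lem:cong}(3), the triples $(\lambda,u,v)$ have measure $O(p^{s-3i})$. The pairs $(u,v)$ therefore have measure $O(p^{s-2i})$, which gives (c).

For (d), put $b=\min(k,\beta(a,P))$ and let $\cH$ be the Hessian matrix of $F$ at $P$. On the span of $Y_1,Y_2$ it induces the polar form of $h_2$, and $\cH P=2\nabla F(P)$. Hence the bilinear form $\cH$ vanishes modulo $p^b$ on $a^\perp\times a^\perp$. Choose a primitive vector $Y=(0,y_1,y_2,0)$ in $a^\perp$. Modulo $p^b$, both $N$ and $y_1N_u+y_2N_v\equiv\cH Y$ are multiples of $a$, and $y_1g_u+y_2g_v\equiv\nabla F(P)\cdot Y\equiv0$. After an invertible column operation, two columns of $M$ are thus multiples of $(a,0)$ modulo $p^b$. It follows that $b\leq s$.

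\medskip\noindent\emph{Points near a cusp.}
It remains to treat the case where $f=c(x_1^2x_3-x_2^3)$ and $p\mid x_1$. We may assume that $c^3\mid\nu$. Put $k_0=k-\ord c\geq1$. Then $x_1^2x_3\equiv x_2^3\bmod p^{k_0}$. Hence $p\mid x_2$, and we may take $x_3=1$.

The points with $2\ord x_1\geq k_0$ also have $3\ord x_2\geq k_0$. They form one family with a single cell and $j=s=0$. The determinant of four of them has order at least $k+k_0/2+k_0/3$. This gives (b), and the other properties are trivial.

Every other point has $\ord x_1=3t$ and $\ord x_2=2t$ for an integer $t$ with $0<6t<k_0$. We form one family for each $t$, with $j=k_0-6t$ and $s=0$. The vector
\[
P'=(x_0',x_1',x_2',1)=(p^{-6t}x_0,\,p^{-3t}x_1,\,p^{-2t}x_2,\,1)
\]
is a zero of the form $F'=p^{-6t}F(p^{6t}x_0,p^{3t}x_1,p^{2t}x_2,x_3)$, which has integer coefficients. With the unit $\tau=x_1'/x_2'$ we have $P'\equiv(0,\tau^3,\tau^2,1)\bmod p^j$. A cell is obtained by fixing $\tau$ modulo $p^j$. Then (a) and the first part of (b) hold. The derivative $\partial F'/\partial x_3$ at $P'$ is congruent to $cx_1'^2$ modulo $x_0'$, so it has order $\ord c$. By Lemma \ref{lem:four}, four points of a cell satisfy
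\[
\ord\det(P_1,\dots,P_4)\geq11t+4j-\ord c.
\]
Since $k-j=6t+\ord c$, this proves (b).

If two points of the family, with parameters $\tau$ and $\tilde\tau$, satisfy the condition in (c), then the exterior product of their gradients vanishes modulo $p^i$. The last two entries of $\nabla F(P)$ are congruent to $-3cx_2^2$ and $cx_1^2$ modulo $p^k$. Therefore
\[
3c^2p^{10t}(\tau^2-\tilde\tau^2)\equiv0\bmod p^i.
\]
This leaves $O(p^{j-i+10t})$ cells, and $j-i+10t\leq2(k-i)$.

Finally, no complex plane section of $X$ has a triple point at a point of $D$ with $x_3\neq0$. Indeed, the plane would be the tangent plane there. At the cusp this plane is $H$, and $D$ has multiplicity $2$. At a smooth point of $D$, the tangent line to $D$ would meet $D$ with multiplicity $3$, but the only flex of $D$ has $x_3=0$. Having a triple point at $P$ is a polynomial condition on $P$ and $a$, once a coordinate of $a$ is normalized to be $1$. This condition and the equation $x_0=0$ hold modulo $p^{\min(j,\beta(a,P))}$. So (d) follows from Lemma \ref{lem:cong}(1).
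\end{proof}

\subsection{Almost tangent planes}

\begin{lem}\label{lem:planes}
For each $p$ in a finite set of primes, let $k_p>e_p$ and $0\leq m_p\leq\ceil{k_p/2}$. Put $\rho=\prod p^{m_p}$, and let $1\leq A\leq\rho$. There are $O(\rho^\eps A^2)$ primitive $a\in\ZZ^4$ with $\abs a\leq A$ such that, for each of these primes, $\ord_p(a\wedge\nabla F(P))\geq m_p$ for some $P\in\cP_{k_p}$.
\end{lem}

\begin{proof}
Let $W\subset\AA^4_\QQ$ be the union of the first coordinate axis and of the closure of $\{\nabla F(0,\xi):f(\xi)=0\}$. It is a cone of dimension at most $2$.

Let $P=(x_0,x)\in\cP_k$ and $l=\ord\nabla f(x)$. If $l\geq k/2$, then $\nabla F(P)$ lies on the first axis modulo $p^{\ceil{k/2}}$. If $l<k/2$, Hensel's lemma gives a zero $\xi$ of $f$ with $\xi\equiv x\bmod p^{k-l}$. In both cases $\nabla F(P)$ is congruent modulo $p^{\ceil{k/2}}$ to a $\ZZ_p$-point of $W$. Put $\rho'=\rho/\gcd(\rho,\nu)$. By \eqref{eq:grad}, each $a$ to be counted is congruent to a $\ZZ_p$-point of $W$ modulo every prime power $p^m$ dividing $\rho'$. By Lemma \ref{lem:cong}(4), these vectors lie in $O(\rho^\eps d^2)$ classes modulo any divisor $d$ of $\rho'$.

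If $A\geq\rho'$, we take $d=\rho'$ and are done, as $A\leq\nu\rho'$. Otherwise choose $d$ and a prime $p$ with $dp\mid\rho'$ and $d\leq A<dp$. Fix a class modulo $d$ and write $a=a^0+dy$, with $\abs y\leq2A/d<2p$. For each set of three coordinates, fix a non-zero polynomial in these coordinates vanishing on $W$. Substitute $a^0+dy$ in it and divide by the content. The result is a polynomial in three of the $y_l$, of bounded degree and non-zero modulo $p$, that vanishes modulo $p$ at all the $y$ under consideration. These four polynomials define a set of dimension at most $2$ over $\FF_p$. The trivial bound leaves $O((A/d)^2)$ vectors $y$ in each class.
\end{proof}

\section{Plane sections}\label{sec:planes}

\subsection{Determinant lemma}

\begin{lem}\label{lem:det}
Let $h=h_1+h_2+h_3\in\ZZ_p[u,v]$, with $h_l$ homogeneous of degree $l$. Let $j\geq0$ be an integer, and put
\[
i=\min(j,\ord h_1),\qquad b=\min(j,\ord h_1,\ord h_2).
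\]
If $z_1,\dots,z_n\in(p^j\ZZ_p)^2$ are zeros of $h$ and $\psi_1,\dots,\psi_n\in\ZZ_p[u,v]$, then
\[
\ord\det(\psi_l(z_m))\geq\binom n2\Bigl(j-\frac{i+b}2\Bigr).
\]
\end{lem}

\begin{proof}
We work over $\cO=\ZZ_p[\sqrt p]$, and allow $h$ and the $\psi_l$ to have coefficients in $\cO$. Let the zeros have order at least $\kappa$, where $\kappa\in\frac12\ZZ$ and $\kappa\geq0$. Say that the gain is $\gamma$ if all the determinants have order at least $\binom n2\gamma$. We begin with two special cases. Both are trivial for $\kappa=0$, so assume that $\kappa>0$.

\emph{If $\ord h_1=0$, the gain is $\kappa$.} By the implicit function theorem, one variable, say $v$, is given on the zeros by a series in $u\cO[[u]]$. The determinant is then a convergent $\cO$-linear combination of determinants formed with $n$ distinct powers of $u$.

\emph{If $\ord h_2=0$, the gain is $\kappa-\lambda/2$, where $\lambda=\min(\kappa,\ord h_1)$.} We may assume that $\lambda>0$. After a linear change of variables, the coefficient of $v^2$ is a unit. By Weierstrass division, $\cO[[u,v]]/(h)$ is generated by $1$ and $v$ over $\cO[[u]]$. So it suffices to consider $n$ distinct monomials of the form $u^m$ or $u^mv$. Their degrees add up to at least $\lfloor n^2/4\rfloor\geq\frac12\binom n2$. The substitution $(u,v)=p^\lambda(U,V)$ therefore gains $\lambda/2$. If $\lambda<\kappa$, the first case applies to $p^{-2\lambda}h(p^\lambda U,p^\lambda V)$ and gains a further $\kappa-\lambda$.

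In general, put $\mu=\min(\frac12\ord h_1,\ord h_2)$. If $\mu\geq j$, then $i=b=j$ and there is nothing to prove. Otherwise $\mu\leq b$. The polynomial $p^{-3\mu}h(p^\mu U,p^\mu V)$ has coefficients in $\cO$ and falls under one of the two cases, with $\kappa=j-\mu$. The gain is
\[
j-\mu-\tfrac12\min(j-\mu,\ord h_1-2\mu)=j-\tfrac12\min(j+\mu,\ord h_1)\geq j-\tfrac12(i+b).\qedhere
\]
\end{proof}

\subsection{The height of the plane}

In the next statement, $F$ is a fixed absolutely irreducible integral cubic form and $X$ is the surface it defines.

\begin{prop}\label{prop:section}
Let $q\geq1$. Let $a\in\ZZ^4$ be primitive with $\abs a\ll q^3$, and assume that the section of $X$ by the plane $a\cdot x=0$ is geometrically integral. Let $\Sigma$ be a set of points of this section, represented by primitive integer vectors of size $O(q)$. Let $\gamma_p\geq0$ be given for $p\mid q$, and put $G=\prod p^{\gamma_p}$. Assume that
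\[
\ord_p\det(\psi_l(P_m))\geq\binom n2\gamma_p
\]
for all $p\mid q$, all $n$, all $P_1,\dots,P_n\in\Sigma$ and all integral forms $\psi_1,\dots,\psi_n$ of a common degree. Then
\[
\#\Sigma\ll q^\eps\Bigl(1+\frac{q^{2/3}}{G\abs a^{1/3}}\Bigr).
\]
\end{prop}

\begin{proof}
We may assume that $q$ is large. Let $T$ be the right-hand side. The curve has at most one singular point, which we discard. For any other $P\in\Sigma$, the vector $q\,a\wedge\nabla F(P)$ is non-zero and of size $q^{O(1)}$, so it is divisible by only $O(1)$ primes larger than $T$. Hence there is a set of $O(1)$ primes $\ell\in(T,2T]$, not dividing $q$, such that each $P$ reduces to a smooth point of the section modulo one of them. For each $\ell$ there are $O(T)$ such points modulo $\ell$. It suffices to show that the set $\Sigma'$ of elements of $\Sigma$ reducing to one of these points has bounded cardinality.

Let $V_d$ be the part of degree $d$ of $\QQ[x_0,\dots,x_3]/(F)$, with a basis of monomials. Its dimension is $(3d^2+3d+2)/2$. The subspace $(a\cdot x)V_{d-1}$ has dimension $m=(3d^2-3d+2)/2$ and codimension $n=3d$. Its Pl\"ucker coordinates are forms of degree $m$ in $a$. They have no common zero in $\PP^3(\CC)$, because $F$ is absolutely irreducible. By the functoriality of heights, the Pl\"ucker point has height $\gg_d\abs a^m$.

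Suppose that the evaluations at $P_1,\dots,P_n\in\Sigma'$ are linearly independent on $V_d$. They then span the annihilator of $(a\cdot x)V_{d-1}$. So the maximal minors of the evaluation matrix represent this Pl\"ucker point, up to order and signs. These minors are integers of size $O_d(q^{dn})$. By Lemma \ref{lem:det}, applied to \eqref{eq:h} at the prime $\ell$ with $j=1$ and $i=b=0$, they are divisible by $\ell^{\binom n2}$. Their greatest common divisor is thus at least $(G\ell)^{\binom n2}$, and
\[
(G\ell)^{\binom n2}\abs a^m\ll_dq^{dn}.
\]
As $m/\binom n2=\frac13+O(1/d)$ and $dn/\binom n2=\frac23+O(1/d)$, this gives
\[
G\ell\abs a^{1/3}\ll_dq^{2/3+O(1/d)}.
\]
For $d$ large in terms of $\eps$, this contradicts $\ell>T$.

The evaluations at the points of $\Sigma'$ therefore span a space of dimension less than $n$. Some form of degree $d$ outside the ideal $(F,a\cdot x)$ vanishes on $\Sigma'$, and B\'ezout's theorem gives $\#\Sigma'\leq3d$.
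\end{proof}

\section{Points of given denominator}\label{sec:cubic}

In this section $F$ is as in Theorem \ref{thmC}. We keep the notation $X$, $H$, $f$, $D$ of Setting \ref{setting}, without yet making its assumptions. Constants may depend on $F$, $C$ and $\eps$.

\subsection{Reduction to Setting \ref{setting}}

Any fixed curve on $X$ contains $O(q)$ of the points $(q:x)$ to be counted, by the trivial bound. If the singular locus of $X$ had dimension one, its one-dimensional part would be a line defined over $\QQ$, which meets $H$ in a rational point. So $X$ has isolated singularities. As it is not a cone, it contains only finitely many lines \cite{BW}. We discard the points on these lines.

\begin{lem}\label{lem:linear}
Theorem \ref{thmC} holds if $f$ is reducible over $\QQ$.
\end{lem}

\begin{proof}
After a change of variables in $\mathrm{GL}_3(\ZZ)$, we have $F=x_0Q_0+x_1Q_1$. Put $\bar Q_l=Q_l(0,0,x_2,x_3)$. For fixed $x_1$, the quadratic part of $F(q,x)$ in $x_2,x_3$ is $q\bar Q_0+x_1\bar Q_1$. Its discriminant is not identically zero as a form in $q$ and $x_1$. Otherwise $\bar Q_0$ and $\bar Q_1$ would be multiples of the square of one rational linear form, whose zero would be a rational singular point of $X$ on $H$.

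So the discriminant vanishes for at most two values of $x_1$, which contribute $O(q)$ points. Every other value gives either two lines of $X$, or a conic with $O(q^\eps)$ points by Lemma \ref{lem:conic}.
\end{proof}

From now on $f$ is irreducible over $\QQ$. Then $D$ is geometrically integral or consists of three conjugate lines. Its singular locus is empty, a rational point, or three conjugate points. A non-empty Galois-stable subset of it therefore contains a real point. Since singular points of $X$ on $H$ are singular on $D$, it follows that $X$ is smooth along $D$.

\begin{lem}\label{lem:triple}
Theorem \ref{thmC} holds if $D$ consists of three concurrent lines.
\end{lem}

\begin{proof}
After a change of variables in $\mathrm{GL}_3(\ZZ)$, the form $f$ depends only on $x_1,x_2$. As $X$ is smooth at $(0:0:0:1)$, the monomial $x_0x_3^2$ occurs in $F$.

Every solution satisfies $q\mid f(x_1,x_2)$. Let $k=\ord_pq\geq1$ and $m=\ord_p(x_1,x_2)$. If $3m\geq k$, then $(x_1,x_2)\in p^{\ceil{k/3}}\ZZ^2$. If $3m<k$, then the projective point $p^{-m}(x_1,x_2)$ has $O(1)$ possible values modulo $p^{k-3m}$, by Lemma \ref{lem:cong}(2). Each of them confines $(x_1,x_2)$ to a lattice of index $p^{k-m}$ containing $p^k\ZZ^2$. Hence $(x_1,x_2)$ lies in one of $O(q^\eps)$ lattices that contain $q\ZZ^2$ and have index at least $q^{2/3}$.

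Take a reduced basis $b_1,b_2$ of one of these lattices, and write $(x_1,x_2)=y_1b_1+y_2b_2$. Then $\abs{y_l}\leq B_l$, where $2\leq B_2\leq B_1$ and $B_1B_2\ll q^{4/3}$. Fix $y_2$. The equation is quadratic in $x_3$ with constant leading coefficient. Its discriminant has degree exactly $3$ in $y_1$, because $f(b_1)\neq0$. So the equation is absolutely irreducible. Theorem \ref{thm:known}(2), with $T\geq(Cq)^2$, gives $O(q^\eps B_1^{1/2})$ solutions. We conclude since $B_2B_1^{1/2}\leq(B_1B_2)^{3/4}\ll q$.
\end{proof}

In the remaining cases, $D$ has at most nodes or is a cuspidal cubic. In the second case the cusp, the flex and their tangents are rational. So $f$ is proportional to $l_1^2l_3-l_2^3$ for independent integral linear forms $l_1,l_2,l_3$. We take these as coordinates, multiply $F$ by an integer, and enlarge $C$. We are now in Setting \ref{setting}.

We discard one more finite set of curves. A smooth conic of $X$ in a rational plane is residual to a rational line $L$ of $X$, and $L\not\subset H$ because $f$ is irreducible. The tangent plane at $L\cap H$ contains $L$, so $D$ is smooth at this point. All but finitely many lines of $H$ through it meet $D$ in three distinct points. Hence only finitely many of these conics are parabolas, and we discard them. By Lemma \ref{lem:conic}, we then have the following property.
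\begin{itemize}
\item[$(\dagger)$] A rational plane whose section with $X$ is not geometrically integral contains $O(q^\eps)$ of the remaining points.
\end{itemize}

\subsection{Proof of Theorem \ref{thmC}}

Dividing by $\gcd(q,x)$ and summing over the divisors of $q$, we may restrict to primitive vectors $P=(q,x)$. Put $k_p=\ord_pq$. Products below run over the primes with $k_p>e_p$, so that $\prod p^{k_p}\geq q/\nu$.

Choose one family of Proposition \ref{prop:cells} for each of these primes. There are $\prod O(k_p)\ll q^\eps$ choices, and we count the points belonging to one of them. Put
\[
q_1=\prod p^{j_p},\qquad\sigma=\prod p^{s_p}.
\]
From now on, a \emph{cell} is the set of points to be counted that lie in a given $p$-adic cell for each $p$. By (a), the number of cells is
\begin{equation}\label{eq:number}
\ll q^\eps q_1/\sigma.
\end{equation}
In particular, the cells with $O(q^{1+\eps}/q_1)$ points contribute $O(q^{1+\eps})$ in total.

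\medskip\noindent\emph{Cells not contained in a plane.}
Let $\Lambda\subset\ZZ^3$ be the lattice generated by the differences of the vectors $x$ of such a cell. The determinant of four vectors $(q,x)$ is $q$ times a determinant of three differences. By (b), the covolume of $\Lambda$ is
\[
\gg q^{-1}q_1^4(q/q_1)^{11/6}.
\]
Moreover $\Lambda$ contains three independent vectors of size $O(q)$. Take a point of the cell as origin and a reduced basis of $\Lambda$. The points of the cell then have integer coordinates with $\abs{y_l}\leq B_l$, where
\[
2\leq B_3\leq B_2\leq B_1,\qquad B_1B_2B_3\ll(q/q_1)^{13/6}.
\]
For each value of $y_3$ there are $O(q^\eps B_1^{1/3})$ points, by Theorem \ref{thm:known}(1) or by $(\dagger)$. The cell therefore has
\[
\ll q^\eps B_3B_1^{1/3}\leq q^\eps(B_1B_2B_3)^{4/9}\ll q^\eps(q/q_1)^{26/27}
\]
points, which is $O(q^{1+\eps}/q_1)$.

\medskip\noindent\emph{Cells contained in a plane.}
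A cell contained in a line has at most three points. Any other planar cell spans a plane $a\cdot x=0$, with $a\in\ZZ^4$ primitive and $\abs a\ll q^3$. By $(\dagger)$, we may assume that the section is geometrically integral. Choose a point $P$ in the cell and put
\[
i_p=\min\bigl(j_p,\ord_p(a\wedge\nabla F(P))\bigr),\qquad r=\prod p^{i_p}.
\]
As $r\mid q_1$, we may restrict to the cells with a given value of $r$.

By (b), if $j_p\geq1$ then each point of the cell is a $p$-adic unit times $P+uY_1+vY_2$, with $u,v\in p^{j_p}\ZZ_p$. Apply Lemma \ref{lem:det} to the polynomial \eqref{eq:h}, and bound the integer $b$ of that lemma by (d). This shows that Proposition \ref{prop:section} applies with $G\gg q_1/(r\sigma)^{1/2}$. So the cell has
\[
\ll q^\eps\bigl(1+E\abs a^{-1/3}\bigr)\text{ points},\qquad\text{where }E=\frac{q^{2/3}(r\sigma)^{1/2}}{q_1}.
\]
The term $1$ is acceptable by \eqref{eq:number}. It remains to sum $E\abs a^{-1/3}$ over the cells. Put
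\[
\rho=\prod p^{\min(i_p,\ceil{k_p/2})}.
\]
Since $i_p\leq k_p$, we have $r^{3/2}\leq q\rho$. By \eqref{eq:number}, the cells with $\abs a>\rho$ contribute
\[
\ll q^\eps\,\frac{q_1}\sigma\,E\rho^{-1/3}\leq q^{2/3+\eps}r^{1/2}\rho^{-1/3}\leq q^{1+\eps}.
\]

Now let $1\leq A\leq\rho$, and let $K$ be the number of cells with $A/2<\abs a\leq A$. Lemma \ref{lem:planes} leaves $O(q^\eps A^2)$ planes. By (c), each plane arises from $O(q^\eps\sigma q^2/r^2)$ cells. Together with \eqref{eq:number}, this gives
\[
K\ll q^\eps\min\Bigl(\frac{q_1}\sigma,\frac{A^2\sigma q^2}{r^2}\Bigr)
\leq q^\eps\Bigl(\frac{q_1}\sigma\Bigr)^{5/6}\Bigl(\frac{A^2\sigma q^2}{r^2}\Bigr)^{1/6}.
\]
Consequently
\[
KEA^{-1/3}\ll q^{1+\eps}\Bigl(\frac r{q_1\sigma}\Bigr)^{1/6}\leq q^{1+\eps}.
\]
Summing over the values $A=\rho/2^l\geq1$ completes the proof.\qed

\section{Convex surfaces}\label{sec:convex}

In this section $\Omega$ is a strictly convex body with $C^\infty$ boundary $S$. Constants may depend on $S$ and $\eps$.

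\subsection{Coverings by algebraic surfaces}

The first lemma is the real determinant method of \cite{BP} and \cite{Pi04}.

\begin{lem}\label{lem:cover}
The set $RS\cap\ZZ^3$ is contained in the union of the zero sets of $O(R^\eps)$ non-zero integer polynomials of degree $O(1)$.
\end{lem}

\begin{proof}
Cover $S$ by the images of finitely many smooth maps $\phi:[0,1]^2\to S$. Fix $d$, and put $n=\binom{d+3}3$. Let $t_1,\dots,t_n$ lie in a square of side $\eta$, with $R\phi(t_l)\in\ZZ^3$. The determinant of the values at these lattice points of the monomials of degree at most $d$ is an integer. By Taylor's formula it is $O_d(R^{dn}\eta^m)$, where $m\gg n^{3/2}$ is the least possible sum of the degrees of $n$ distinct monomials in two variables. So it vanishes when $\eta$ is a small constant times $R^{-dn/m}$. The lattice points coming from one such square are then zeros of one non-zero integer polynomial of degree at most $d$. Since $dn/m=O(d^{-1/2})$, it suffices to take $d$ large.
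\end{proof}

\begin{lem}\label{lem:contact}
Assume that no non-zero real polynomial of degree at most $3$ vanishes to infinite order at a point of $S$, after restriction to $S$. Then each such polynomial has $O(R)$ zeros in $S\cap R^{-1}\ZZ^3$, uniformly in the polynomial.
\end{lem}

\begin{proof}
Normalize the polynomials to have norm $1$. By compactness, it suffices to treat the polynomials $\Phi$ near a given $\Phi_0$ and the points near a given $y\in S$. After permuting the coordinates, $S$ is a graph $x_3=\phi(x_1,x_2)$ near $y$. The Taylor series at $y$ of $\Phi_0(x_1,x_2,\phi)$ has a non-zero homogeneous part, of degree $m$ say. So the $m$-th derivative of this function along some non-zero $w\in\ZZ^2$ does not vanish at $y$. The same holds for all $\Phi$ near $\Phi_0$, on a fixed disc $U$. By Rolle's theorem, $\Phi(x_1,x_2,\phi)$ has at most $m$ zeros in $U$ on each line of direction $w$. The points of $U\cap R^{-1}\ZZ^2$ lie on $O(R)$ such lines.
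\end{proof}

\subsection{Ovals of cubic surfaces}

\begin{prop}\label{prop:oval}
Assume that $S$ lies in the zero set of a real cubic polynomial $\Phi$ with no real linear factor. Then $Z_S(R)\ll R^{1+\eps}$.
\end{prop}

\begin{proof}
The polynomial $\Phi$ is absolutely irreducible. Let $X\subset\PP^3$ be the surface it defines, and let $\Phi_l$ be its homogeneous part of degree $l$. A real line through an interior point of $\Omega$ meets $S$ in two distinct points. This has four consequences.
\begin{enumerate}
\item $X$ has no real singular point at infinity. Otherwise all the lines joining that point to the interior of $\Omega$ would lie in $X$, by B\'ezout's theorem.
\item $X$ is not a cone. Otherwise its vertex would be unique, hence real, and again all the lines joining it to the interior would lie in $X$.
\item $\Phi_0\neq0$. Otherwise every real line through the origin on which $\Phi_1$ vanishes would lie in $X$, and $X$ would contain a plane.
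\item $\Phi_1$ and $\Phi_2$ are not both zero. Indeed, $\Phi_3(x)t^3+\Phi_0$ has at most one real root $t$.
\end{enumerate}

The points of $RS$ are zeros of
\[
\Phi^R=\Phi_3+R\Phi_2+R^2\Phi_1+R^3\Phi_0.
\]
Suppose that $\Phi^R$ is not proportional to a rational polynomial. Write it as a combination of rational polynomials, with real coefficients that are linearly independent over $\QQ$. Each of these polynomials vanishes at the integral zeros of $\Phi^R$, and any non-zero one is coprime to $\Phi^R$. The trivial bound gives $Z_S(R)\ll R$.

We may thus restrict to the $R$ for which $\Phi^R$ is proportional to a rational polynomial. If there is one, we dilate $\Omega$ by it and scale $\Phi$, so that $\Phi$ has integer coefficients. For any other such $R$, the polynomial $\Phi^R$ is then itself rational, as $\Phi_3\neq0$. By (3) and (4), $R^3$ and one of $R$, $R^2$ are rational. Hence $R=q/w$ for coprime positive integers $q$ and $w$. If $x\in RS\cap\ZZ^3$, then $R$ is a root of the integer polynomial
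\[
\Phi_0T^3+\Phi_1(x)T^2+\Phi_2(x)T+\Phi_3(x).
\]
So $w$ divides $\Phi_0$, and $q\ll R$. Let $F$ be the homogenization of $\Phi$. Then $F(q,wx)=0$ and $\abs{wx}\ll q$. By (1) and (2), Theorem \ref{thmC} applies to $F$ and gives the result.
\end{proof}

\subsection{Proofs of Theorems \ref{thmA} and \ref{thmB}}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose first that a non-zero real polynomial of degree at most $3$ vanishes on $S$, and take one of least degree. It has no real linear factor, since the complement of a plane in $S$ is dense. If its degree is $3$, we apply Proposition \ref{prop:oval}. If its degree is $2$, each horizontal plane meets $RS$ in an ellipse or in at most one point. We then apply Lemma \ref{lem:conic} to the $O(R)$ integral values of $x_3$.

Otherwise, by $(*)$, the hypothesis of Lemma \ref{lem:contact} holds. By Lemma \ref{lem:cover}, it suffices to count the zeros in $RS\cap\ZZ^3$ of a polynomial $g$ of degree $\delta=O(1)$, irreducible over $\QQ$, uniformly in $g$.

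If $\delta\leq3$, there are $O(R)$ zeros, by Lemma \ref{lem:contact} applied to $g(Rx)$. If $g$ is not absolutely irreducible, its rational zeros lie on a curve of bounded degree, and there are again $O(R)$.

In the remaining case, $g$ defines a geometrically integral surface of degree $\delta\geq4$. Its singular locus contributes $O(R)$ points. By Theorem \ref{thm:known}(3), all but $O(R^{1+\eps})$ of the other points lie on $O(R^{1/2+\eps})$ geometrically integral curves of bounded degree. A line meets $RS$ in at most two points, by strict convexity. Each other curve contributes $O(R^{1/2+\eps})$ points, by Theorem \ref{thm:known}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
A closed analytic surface in $\RR^3$ that contains a segment contains the whole line through it. As $S$ is compact, $\Omega$ is strictly convex. As $S$ is connected, $(*)$ follows from the identity theorem. So Theorem \ref{thmB} applies.
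\end{proof}

\begin{remark}\label{rem:smooth}
If $(*)$ fails, Lemma \ref{lem:contact} is not available, and Lemma \ref{lem:cover} may produce cubic surfaces that are not dilates of a fixed one. Theorem \ref{thmC} does not apply to them, because its constant depends on $F$. Treating them in the same way as the surfaces of higher degree would require the bound $O(B^{1+\eps})$ for integral points off the lines of an affine cubic surface, uniformly in the coefficients. To our knowledge this bound is open.
\end{remark}

\end{document}
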